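\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}

\begin{document}

\noindent{\Large\bf The brittle limit of a dynamic visco-elastic cohesive interface: Griffith's criterion with velocity-dependent toughness}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\small{\bf Abstract.} We consider the anti-plane dynamics of two visco-elastic half-planes joined, ahead of an initial crack, by a cohesive interface with activation threshold, softening and elastic unloading. The material has Kelvin--Voigt viscosity $\eta$ and possibly a memory term, and the load is non-decreasing in time. We determine the limit as the cohesive length $\eps$ vanishes, in every regime of $\eta/\eps$. If $\eta/\eps\to\infty$ the crack does not move, which is the visco-elastic paradox. If $\eta/\eps\to\lambda<\infty$ the evolutions converge to an elastodynamic crack which obeys Griffith's criterion with a toughness $\Gamma_\lambda(v)$, given by a cell problem. The cohesive law is rate-independent, yet $\Gamma_\lambda$ is strictly increasing in the crack speed $v$ whenever $\lambda>0$ or memory is present. Nothing is assumed on the motion of the tip or on the process zone. The proof rests on a comparison principle, valid in the presence of inertia, for a half-order derivative of the opening.}

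\section{Introduction}

In most materials the energy needed to advance a crack depends on its speed, and the usual explanation is viscous dissipation around the tip. Sharp crack models do not support this explanation. In a Kelvin--Voigt body the energy balance holds without any surface term, however the crack grows, so that Griffith's criterion forbids propagation \cite{DML,Tasso,CCS}. This is the \emph{visco-elastic paradox} \cite{Slepyan}.

In mechanics the remedy has long been known: one gives the tip a length scale by means of a cohesive zone \cite{Barenblatt}. For steady cracks this leads to a velocity-dependent fracture energy; see \cite{Schapery,Greenwood,deGennes,Knauss} without inertia and \cite{Willis,Walton} with inertia. Accelerating cracks have been studied by transform and numerical methods \cite{WH,LW}. When the steady relation is used as an equation of motion, it is postulated that the process zone stays small and behaves at each instant like that of a steady crack.

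On the mathematical side, Negri and Scala \cite{NS} proved existence and the energy identity for the dynamic Kelvin--Voigt cohesive model at fixed cohesive length. For sharp cracks, growth is compatible with a viscosity which degenerates at the tip \cite{CS}, and evolutions with a given toughness exist under a priori regularity constraints on the crack \cite{DMLT,Cianci}. Brittle limits are known for adhesive contact at fixed viscosity \cite{RT}, and for non-local models with prescribed crack length \cite{LJ}. We know of no derivation of a velocity-dependent Griffith law from the cohesive initial value problem. Giving one is the purpose of this paper.

\medskip
We use the model of \cite{NS} in the plane, with interface $K=\{y=0\}$ and initial crack $\{x<0\}\subset K$. The displacement $u$ starts from rest and solves
\begin{equation}\label{strong}
\begin{cases}
\ddot u=\operatorname{div}\sigma,\quad \sigma=\nabla u+\eta\nabla\dot u+\int_0^t m\big(\frac{t-t'}{\eps}\big)\nabla\dot u(t')\,dt' &\text{in }\R^2\setminus K,\\[3pt]
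\sigma^+\cdot e_2=\sigma^-\cdot e_2=\tau-g&\text{on }K.
\end{cases}
\end{equation}
Here $g$ is the load and $\tau$ is the cohesive traction. The cohesive law has strength $\eps^{-1/2}$ and critical opening $\eps^{1/2}$, so its fracture energy $G_c$ is independent of $\eps$. The choice $m=0$ gives the material of \cite{NS}.

We prove that if $\eta/\eps\to\lambda<\infty$, then both ends of the process zone converge to a single $C^1$ curve $\ell(t)$, characterized by
$$
0\le\dot\ell<1,\qquad \mathcal G\le\Gamma_\lambda(\dot\ell),\qquad \dot\ell\,\big(\mathcal G-\Gamma_\lambda(\dot\ell)\big)=0 .
$$
The limit body is purely elastic, and $\mathcal G$ is its dynamic energy release rate. Viscosity survives only in the function $\Gamma_\lambda$. If $\eta/\eps\to\infty$, in particular if $\eta$ is fixed, the crack stays at rest. Thus the paradox occurs exactly when the viscous length is large compared with the cohesive length.

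The statements are in Section \ref{s.main}, and the proof has three parts. In Section \ref{s.obstacle} we factor the Neumann-to-Dirichlet map into two operators with positive kernels. For the intermediate unknown, \eqref{strong} becomes an order-preserving obstacle problem. In Section \ref{s.steady} we construct steady cracks for every subsonic speed and turn them into strict barriers. In Section \ref{s.proofs} we use the barriers to trap the process zone.

Several ingredients are borrowed. The Wiener--Hopf factorization is classical in crack dynamics, and in the elastic case it gives Kostrov's solution \cite{Kostrov,Freund,Slepyan}. Hanyga and Seredy\'nska observed that the visco-elastic wave number is a complete Bernstein function \cite{SH,Hanyga}. The sliding method and the use of travelling waves as barriers come from reaction-diffusion equations \cite{BN,FM,BS}. The new point is that the first two facts together give a comparison principle for the non-linear dynamic problem.

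Our setting is in some respects narrower than that of \cite{NS}. The body is unbounded, the interface is straight, and the load is non-decreasing in time, though its spatial profile is essentially arbitrary. Uniqueness at fixed $\eps$ is proved among solutions with non-negative opening.

\section{Setting and preliminaries}

\subsection{Geometry and spaces}

We identify $K$ with $\R$ and set $\Omega=\R^2\setminus K$ and $\U=H^1(\Omega)$. The opening $w=\jump u=u^+-u^-$ satisfies
\begin{equation}\label{trace}
\|\jump u\|_{L^2(K)}^2\le C\|u\|_{L^2}\|\nabla u\|_{L^2}.
\end{equation}
The density and the relaxed shear modulus are equal to $1$. Evolutions are extended by zero to $t\le0$. We write $A\asymp B$ if $A/B$ lies between two positive constants depending only on the cohesive law.

\subsection{Energies and load}

The following hypotheses on the cohesive energy density $\hat\psi$, the memory kernel and the load are in force throughout.
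\begin{itemize}
\item[\it(H1)] $\hat\psi(0)=0$, and $f=\hat\psi'$ is Lipschitz and non-increasing on $[0,\infty)$, with $f(0)=1$, $f>0$ on $[0,1)$ and $f=0$ on $[1,\infty)$.
\item[\it(H2)] $m$ is completely monotone, bounded and integrable on $(0,\infty)$. The case $m=0$ is allowed.
\item[\it(H3)] $g(t,x)$ is bounded and vanishes for $t\le0$ and for $|x|\ge x_g$. It is Lipschitz in $x$, uniformly in $t$, and it is non-decreasing and left-continuous in $t$.
\end{itemize}
Up to a choice of units, (H1) covers all the laws of \cite{NS}. Suddenly applied loads satisfy (H3). We set $f=1$ on $(-\infty,0)$ and
$$
G_c=\hat\psi(1),\qquad f_\eps(w)=\eps^{-1/2}f(\eps^{-1/2}w).
$$
In terms of the maximal opening $\xi(t,x)=\max_{t'\le t}|w(t',x)|$, the traction-separation law of \cite{OP,NS} reads
\begin{equation}\label{law}
\begin{cases}
\tau=0&\text{if }x<0,\\
\tau=f_\eps(\xi)\,w/\xi&\text{if }x>0,\ \xi>0,\\
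|\tau|\le\eps^{-1/2}&\text{if }x>0,\ \xi=0 .
\end{cases}
\end{equation}

\subsection{Subordinators}

Probabilistic notation will be a convenient way to write positive kernels. A complete Bernstein function has the form $h(s)=c_0+c_1s+\int_0^\infty\frac{s}{s+r}\,d\varrho(r)$, with $c_0,c_1,\varrho\ge0$. We use two facts from \cite[Chapters 5--7]{SSV}. First, if $h\neq0$ is such a function, so are $\sqrt h$ and $s/h(s)$. Second, if also $h(0)=0$, there is a subordinator with exponent $h$, that is, a non-decreasing L\'evy process $(X_r)_{r\ge0}$ with $\EE e^{-sX_r}=e^{-rh(s)}$.

By (H2), for $\lambda\in[0,\infty)$ the modulus and the wave number
$$
\mu_\lambda(s)=1+\lambda s+s\int_0^\infty e^{-st}m(t)\,dt,\qquad \gamma_\lambda(s)=\frac{s}{\sqrt{\mu_\lambda(s)}}
$$
are complete Bernstein functions. Let $N^\lambda$ and $\Theta^\lambda$ be subordinators with exponents $\mu_\lambda-1$ and $\gamma_\lambda$. Let $E_1,E_2$ have density $e^{-r}/\sqrt{\pi r}$ on $(0,\infty)$, and take these four objects independent. Then $N^\lambda_{E_1}$ has Laplace transform $\mu_\lambda^{-1/2}$, and $D^\lambda:=N^\lambda_{E_1+E_2}$ has Laplace transform $1/\mu_\lambda$. Expanding $\gamma_\lambda$ at $0$ gives
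\begin{equation}\label{moments}
\EE\,\Theta^\lambda_r=r,\qquad \operatorname{Var}\Theta^\lambda_r=(\lambda+\|m\|_{L^1})\,r .
\end{equation}

\subsection{The cell problem}

Let $I_\pm h(\zeta)=\pi^{-1/2}\int_0^\infty h(\zeta\pm r)r^{-1/2}dr$. A \emph{delay} is a random variable $Y$ with values in $[0,\infty]$ such that $\PP(Y<\delta)>0$ for all $\delta>0$. Given a non-increasing, compactly supported $\theta:[0,\infty)\to[0,1]$, we define for $\zeta\ge0$
\begin{equation}\label{celldef}
\kappa=I_+\theta(0),\qquad \chi=\kappa-I_+\theta,\qquad U=2I_-\chi,\qquad W(\zeta)=\EE\,U(\zeta-Y),
\end{equation}
with $\chi,U,W$ equal to zero on $[-\infty,0]$. The \emph{cell problem} is to find such a $\theta$ with
\begin{equation}\label{cell}
\theta=f(W)\quad\text{on }[0,\infty).
\end{equation}
Here $\zeta$ is the distance behind the tip of a steady crack, $\theta$ is the traction and $W$ is the opening. This is a form of the integral equation studied in \cite{Schapery,Greenwood}.

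The delay corresponding to the speed $v\in[0,1)$ is
\begin{equation}\label{delay}
Y_v=\frac v\alpha\,N^\lambda_{E_1+E_2/\alpha^2},\qquad \alpha=\sqrt{1-v^2}.
\end{equation}
It is a delay because $N_r^\lambda\to0$ as $r\to0$. Conditioning on $E_1,E_2$ gives
\begin{equation}\label{delayLT}
\EE\, e^{-p\alpha Y_v}=\frac{\alpha}{\sqrt{\mu_\lambda(vp)\,(\mu_\lambda(vp)-v^2)}},\qquad p>0 .
\end{equation}

\section{Main results}\label{s.main}

\subsection{Weak solutions}

\begin{definition}
A weak solution is a pair $(u,\tau)$ such that, for every $T>0$,
$$u\in H^1(0,T;\U)\cap H^2(0,T;\U^*),\qquad \tau\in L^2((0,T)\times K),$$
$u(0)=\dot u(0)=0$, the law \eqref{law} holds a.e., and for a.e.\ $t$
\begin{equation}\label{weak}
(\ddot u,\varphi)_\U+\int_\Omega\sigma\cdot\nabla\varphi=\int_K(g-\tau)\jump\varphi\qquad\text{for all }\varphi\in\U .
\end{equation}
\end{definition}

\begin{theorem}\label{t.exist}
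There is $\eps_0>0$, depending only on $g$, such that for all $\eps<\eps_0$ and $\eta>0$ there is exactly one weak solution with $\jump u\ge0$. Its opening is continuous, and it is non-decreasing in time.
\end{theorem}

We denote this solution by $(u_\eps,\tau_\eps)$ and its opening by $w_\eps$. The process zone lies between the points
$$
\ell^-_\eps(t)=\inf\{x>0:\ w_\eps(t,x)<\sqrt\eps\},\qquad
\ell^+_\eps(t)=\sup\big(\{0\}\cup\{x:\ w_\eps(t,x)>0\}\big).
$$

\subsection{The effective toughness}

\begin{theorem}\label{t.cell}
For every delay $Y$ the cell problem has exactly one solution. Set $\Gamma[Y]=\kappa^2$ and $\Gamma_\lambda(v)=\Gamma[Y_v]$. Then $\Gamma_\lambda$ is continuous on $[0,1)$ and $\Gamma_\lambda(0)=G_c$. It is constant if $\lambda=0$ and $m=0$, and strictly increasing otherwise. Moreover:
\begin{itemize}
\item[(a)] If $m=0$ then, uniformly in $\lambda$ and $v$,
$$
\Gamma_\lambda(v)\asymp1+\frac{(\lambda v)^{1/3}+(\lambda v)^{1/2}}{\sqrt{1-v^2}} .
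$$
\item[(b)] If $\lambda=0$ and $\bar\mu=1+m(0^+)$ is the instantaneous modulus, then
$$
\Gamma_0(v)\le G_c\sqrt{\frac{\bar\mu\,(\bar\mu-v^2)}{1-v^2}} .
$$
If $v>0$ and $m$ is replaced by $m(\cdot/t_*)$, then $\Gamma_0(v)$ tends to this bound as $t_*\to\infty$.
\end{itemize}
\end{theorem}

For $v\ll1$, part (b) is the classical prediction that viscosity amplifies the fracture energy up to the ratio of the instantaneous to the relaxed modulus \cite{Schapery,deGennes}. For $v\ll1\ll\lambda v$, part (a) is the square-root law \cite{Greenwood}.

\subsection{The brittle limit}

The load enters the limit through Kostrov's function
\begin{equation}\label{k}
k(t,x)=\frac1{\sqrt\pi}\int_0^\infty g(t-r,x-r)\,\frac{dr}{\sqrt r}.
\end{equation}
By (H3), $k$ is Lipschitz in $x$ and $0\le k\le\bar k:=2\|g\|_\infty\sqrt{2x_g/\pi}$. It is continuous, since $g$ is continuous outside countably many times.

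\begin{theorem}\label{t.limit}
Let $\eps\to0$, and let $\eta=\eta_\eps>0$ satisfy $\lambda_\eps:=\eta_\eps/\eps\to\lambda\in[0,\infty]$.
\begin{itemize}
\item[(i)] If $\lambda=\infty$, then $\ell_\eps^\pm\to0$ locally uniformly on $[0,\infty)$.
\item[(ii)] If $\lambda<\infty$, then $\ell^\pm_\eps\to\ell$ locally uniformly, where $\ell$ is the unique $C^1$ function with $\ell(0)=0$ such that, for all $t\ge0$,
\begin{equation}\label{griffith}
\begin{gathered}
0\le\dot\ell<1,\qquad\mathcal G\le\Gamma_\lambda(\dot\ell),\qquad\dot\ell\,\big(\mathcal G-\Gamma_\lambda(\dot\ell)\big)=0,\\
\text{where}\quad\mathcal G=k(t,\ell)^2\sqrt{(1-\dot\ell)/(1+\dot\ell)} .
\end{gathered}
\end{equation}
\item[(iii)] If $\lambda<\infty$, then $u_\eps\to u_0$ weakly* in $L^\infty(0,T;\U)\cap W^{1,\infty}(0,T;L^2)$ for every $T$. The limit starts from rest and solves the undamped wave equation outside the crack $(-\infty,\ell(t)]\times\{0\}$, whose faces carry only the load $g$. Its traction $\tau_0$ ahead of the tip satisfies
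$$
\lim_{x\downarrow\ell(t)}\sqrt{2\pi(x-\ell(t))}\;\tau_0(t,x)=K_{\rm III}(t):=k(t,\ell)\sqrt{2(1-\dot\ell)} .
$$
\end{itemize}
\end{theorem}

By (iii) we have $\mathcal G=K_{\rm III}^2/\big(2\sqrt{1-\dot\ell^2}\big)$, which is the dynamic energy release rate of $u_0$ \cite{Freund}. In case (ii) the crack does move as soon as $k(t,0)^2>G_c$.

\section{A preliminary obstacle problem}\label{s.obstacle}

In this section $\eps$ and $\eta=\eps\lambda_\eps>0$ are fixed. We set
$$
\mu(s)=\mu_{\lambda_\eps}(\eps s),\qquad\gamma(s)=s/\sqrt{\mu(s)},\qquad\Theta_r=\eps\,\Theta^{\lambda_\eps}_{r/\eps},\qquad D=\eps D^{\lambda_\eps}.
$$
Thus $\Theta$ has exponent $\gamma$ and $D$ has Laplace transform $1/\mu$. Moreover $\EE\Theta_r=r$ and $\operatorname{Var}\Theta_r=\eps(\lambda_\eps+\|m\|_{L^1})r$. Since $\operatorname{Re}\gamma(i\omega)\sim\sqrt{|\omega|/(2\eta)}$ as $|\omega|\to\infty$, each $\Theta_r$ with $r>0$ has a density.

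\subsection{Factorization}

For functions of $(t,x)$ we define $T_r\varphi(t,x)=\EE\,\varphi(t-\Theta_r,x-r)$ and
\begin{gather*}
J\varphi=\frac1{\sqrt\pi}\int_0^\infty T_r\varphi\,\frac{dr}{\sqrt r},\qquad
S_b\varphi=\frac b{2\sqrt\pi}\int_0^\infty e^{-b^2/4r}\,T_r\varphi\,\frac{dr}{r^{3/2}}\quad(b>0),\\
R\varphi(t,x)=\frac2{\sqrt\pi}\int_0^\infty\EE\,\varphi(t-\Theta_r-D,x+r)\,\frac{dr}{\sqrt r}.
\end{gather*}
The operators $J$, $S_b$, $R$ are convolutions with non-negative functions. The first two look to the past and to the left, while $R$ looks to the past and to the right. For $s>0$ they multiply $e^{st+i\omega x}$ by
\begin{equation}\label{symbols}
\frac1{\sqrt{\gamma(s)+i\omega}},\qquad e^{-b\sqrt{\gamma(s)+i\omega}},\qquad\frac{2}{\mu(s)\sqrt{\gamma(s)-i\omega}},
\end{equation}
respectively. Taking $\omega=0$ shows that their kernels are integrable on $\{t\le T\}$ for every $T$. Hence $J$ and $R$ map uniformly bounded functions vanishing for $t\le0$ to functions which are equicontinuous on $\{t\le T\}$. By Lemma \ref{l.linear}, the opening produced by a load $h$ on the interface is $RJh$. Our unknown will be $\phi=J(g-\tau)$, so that $w=R\phi$.

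The function $k_\eps:=Jg$ satisfies $0\le k_\eps\le\bar k$. It vanishes for $x\le-x_g$, and it tends to $0$ as $x\to+\infty$, uniformly for $t\le T$.

The operators $S_b$ form a semigroup of probability kernels, which concentrate at the origin as $b\to0$. Set
\begin{equation}\label{Pb}
P_b\varphi=\frac{\varphi-S_b\varphi}{b}=\frac1{2\sqrt\pi}\int_0^\infty(\varphi-T_r\varphi)\,e^{-b^2/4r}\frac{dr}{r^{3/2}} .
\end{equation}
If $\varphi$ is bounded and Lipschitz, $P_b\varphi$ converges pointwise as $b\to0$ to the same integral with $b=0$, which we denote by $P\varphi$. Since $J=\int_0^\infty S_b\,db$, for bounded $h$ vanishing for $t\le0$ we have at every point
\begin{equation}\label{mean}
P_bJh=\frac1b\int_0^bS_{b'}h\,db' .
\end{equation}
The right-hand side is an approximate identity applied to $h$, and it only involves past times. This will let us argue pointwise with functions which are merely continuous.

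\subsection{Existence}

\begin{proposition}\label{p.obstacle}
There is a bounded $\tau$, vanishing for $t\le0$, such that $\phi=J(g-\tau)$ and $w=R\phi$ are continuous and non-decreasing in $t$, $0\le\phi\le k_\eps$, and a.e.
\begin{equation}\label{obstacle}
0\le\tau\le1_{\{x>0\}}f_\eps(w),\qquad\tau=1_{\{x>0\}}f_\eps(w)\ \text{ on }\{\phi>0\}.
\end{equation}
Moreover $\tau\in L^1((0,T)\times K)$ for every $T$.
\end{proposition}

\begin{proof}
Fix $n\in\mathbb N$. Set $\Lambda=n\eps^{-1/2}$ and $J_\Lambda=\int_0^\infty e^{-\Lambda b}S_b\,db$, so that $J=J_\Lambda+\Lambda JJ_\Lambda$. For bounded $\varphi\ge0$ vanishing for $t\le 0$, let
$$
\tau_n[\varphi]=1_{\{x>0\}}f_\eps(R\varphi)\min\{1,n\varphi\},\qquad
\mathcal M\varphi=J_\Lambda\big(g+\Lambda\varphi-\tau_n[\varphi]\big).
$$
The function $(\varphi,w)\mapsto\Lambda\varphi-f_\eps(w)\min\{1,n\varphi\}$ is non-negative and non-decreasing in both variables on $[0,\infty)^2$. Therefore $\mathcal M$ preserves order, non-negativity and monotonicity in $t$. Also $\mathcal Mk_\eps\le J_\Lambda(g+\Lambda k_\eps)=k_\eps$.

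The iterates $\mathcal M^j0$ thus increase to a fixed point $\phi_n$, which is non-decreasing in $t$ and satisfies $0\le\phi_n\le k_\eps$. Applying $1+\Lambda J$ to the fixed point equation gives $\phi_n=J(g-\tau_n[\phi_n])$.

Since $0\le\tau_n[\phi_n]\le\eps^{-1/2}$, along a subsequence $\tau_n[\phi_n]\to\tau$ weakly* in $L^\infty$, while $\phi_n\to\phi=J(g-\tau)$ and $R\phi_n\to R\phi$ locally uniformly. This gives \eqref{obstacle}. Finally $J\tau\le Jg$. Integrating against $e^{-t}$ and using Tonelli's theorem, we obtain $\iint e^{-t}\tau\le\iint e^{-t}g$.
\end{proof}

From now on $\phi,w,\tau$ are these functions.

\subsection{Absence of secondary cracks}

Condition \eqref{obstacle} imposes the cohesive law where $\phi>0$, whereas \eqref{law} requires it where $w>0$. The next lemma closes this gap. We fix $\eps_0$ by $\eps_0^{-1/2}=1+\|g\|_\infty+\bar k+\operatorname{Lip}_xg$.

\begin{lemma}\label{l.interval}
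Let $\eps<\eps_0$. If $x_1>0$ and $\phi(t_1,x_1)=0$, then $\phi(t,x)=0$ for all $t\le t_1$ and $x\ge x_1$.
\end{lemma}

\begin{proof}
{\bf Step I.} For $t\le t_1$ and $y\ge0$ let
$$
H(t,y)=\frac1{2\sqrt\pi}\int_0^\infty T_r\phi(t,x_1)\,\frac{dr}{(r+y)^{3/2}} .
$$
We claim that
\begin{equation}\label{belowstrength}
H(t,y)+g(t,x_1+y)\le\eps^{-1/2}.
\end{equation}
Since $\phi(t,x_1)=0$, monotone convergence in \eqref{Pb} gives $P_b\phi(t,x_1)\to-H(t,0)$. By \eqref{mean} and (H3) this limit is at least $g(t,x_1)-\eps^{-1/2}$. This proves the claim for $y=0$, and shows that $H(t,\cdot)$ is continuous on $[0,\infty)$.

The region $r+y>1$ contributes at most $\bar k$ to $H$. Hence $-\partial_yH\ge H-\bar k$ for $y>0$. By the choice of $\eps_0$, the left-hand side of \eqref{belowstrength} is decreasing in $y$ wherever it exceeds $\eps^{-1/2}$. The claim follows.

{\bf Step II.} Write $\phi=\phi_1+\phi_2$, with $\phi_2=\phi1_{\{x>x_1\}}$, and suppose that $\phi_2\not\equiv0$ on $\{t\le t_1\}$. Fix $s>0$. Since $\phi\le k_\eps$, the function $e^{-st}\phi_2$ attains a positive maximum on $\{t\le t_1\}$, at a point $z=(t,x_1+y)$ with $y>0$. Comparing $\phi_2$ with a multiple of $e^{st}$ and using \eqref{symbols}, we find
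$$
\liminf_{b\to0}P_b\phi_2(z)\ge\sqrt{\gamma(s)}\,\phi(z),\qquad w(z)=R\phi_2(z)\le\frac{2\phi(z)}{\mu(s)\sqrt{\gamma(s)}} .
$$
Since $\Theta_{r+y}\ge\Theta_r$ and $\phi$ is non-decreasing in time,
$$
-P_b\phi_1(z)\le\frac1{2\sqrt\pi}\int_0^\infty\EE\,\phi(t-\Theta_{r+y},x_1-r)\frac{dr}{(r+y)^{3/2}}\le H(t,y).
$$
On the other hand $P_b\phi(z)\to g(z)-f_\eps(w(z))$, by \eqref{mean} and \eqref{obstacle}. Together with \eqref{belowstrength}, these facts give
$$
\sqrt{\gamma(s)}\,\phi(z)\le\eps^{-1/2}-f_\eps(w(z))\le\frac{\operatorname{Lip}f}{\eps}\,\frac{2\phi(z)}{\mu(s)\sqrt{\gamma(s)}} .
$$
This is false for large $s$.
\end{proof}

Let $a_\eps(t)=\sup(\{0\}\cup\{x:\phi(t,x)>0\})\in[0,\infty]$, a non-decreasing function. By the lemma, $\phi>0$ for $0<x<a_\eps(t)$. For $x>a_\eps(t)$ we have $\phi=w=0$, and letting $b\to0$ in \eqref{Pb} and \eqref{mean} gives
\begin{equation}\label{ahead}
\tau=g+\frac1{2\sqrt\pi}\int_0^\infty T_r\phi\,\frac{dr}{r^{3/2}}\qquad\text{a.e.\ on }\{x>a_\eps(t)\}.
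\end{equation}
With $\ell_\eps^\pm$ defined from $w$, we have $0\le\ell^-_\eps\le\ell^+_\eps\le a_\eps$.

\subsection{Two estimates}

The first estimate is the local form of the comparison principle. Its constant is independent of $\eps$ and $\eta$.

\begin{lemma}\label{l.contact}
Let $\beta$ be bounded and Lipschitz on $\R^2$, let $z=(t,x)$ and $\rho>0$. Set $Q=[t-\rho,t]\times[x-\rho,x]$ and $C_*=\|g\|_\infty+3\rho^{-1/2}(\bar k+\|\beta\|_\infty)$.
\begin{itemize}
\item[(i)] If $\max_Q(\phi-\beta)$ is attained at $z$, with $x>0$ and $\phi(z)>0$, then $P\beta(z)+f_\eps(w(z))\le C_*$.
\item[(ii)] If $\min_Q(\phi-\beta)$ is attained at $z$, then $P\beta(z)+f_\eps(w(z))\ge-C_*$.
\end{itemize}
\end{lemma}

\begin{proof}
By Markov's inequality, $(t-\Theta_r,x-r)\notin Q$ with probability at most $\min\{1,r/\rho\}$. In case (i), formula \eqref{Pb} therefore gives $P_b(\phi-\beta)(z)\ge-4(\pi\rho)^{-1/2}\|\phi-\beta\|_\infty$. Moreover $P_b\phi(z)\to g(z)-f_\eps(w(z))$, by \eqref{mean} and \eqref{obstacle}.

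In case (ii) we have in the same way $P_b(\phi-\beta)(z)\le4(\pi\rho)^{-1/2}\|\phi-\beta\|_\infty$ and $\liminf_{b\to0}P_b\phi(z)\ge-f_\eps(w(z))$.
\end{proof}

The second estimate shows that $\phi$ is close to $k_\eps$ behind a subsonic tip.

\begin{lemma}\label{l.wake}
Let $0<\bar v<1$ and $y>0$. If $\ell^-_\eps(t')\ge x+\eps y-\bar v(t-t')$ for all $t'\le t$, then
$$
0\le k_\eps(t,x)-\phi(t,x)\le C_{\bar v}\,(\lambda_\eps+\|m\|_{L^1})\,y^{-1/2}.
$$
\end{lemma}

\begin{proof}
We have $k_\eps-\phi=J\tau$ and $0\le\tau\le\eps^{-1/2}1_{\{x\ge\ell_\eps^-(t)\}}$. The event $x-r\ge\ell^-_\eps(t-\Theta_r)$ implies $\bar v(\Theta_r-r)\ge\eps y+(1-\bar v)r$. By Chebyshev's inequality,
$$
J\tau(t,x)\le\frac1{\sqrt{\pi\eps}}\int_0^\infty\frac{\eps(\lambda_\eps+\|m\|_{L^1})\,r}{(\eps y+(1-\bar v)r)^2}\,\frac{dr}{\sqrt r}.
$$
The substitution $r=\eps yr'$ concludes the proof.
\end{proof}

\section{Steady cracks}\label{s.steady}

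\subsection{Solution of the cell problem}

Let $\theta$ be as in \eqref{celldef} and not a.e.\ zero. Then $\chi$ is continuous, non-decreasing and positive on $(0,\infty)$, and it equals $\kappa$ beyond the support of $\theta$. The quotient
$$
U(\zeta)/\sqrt\zeta=2\pi^{-1/2}\int_0^1\chi(\zeta r)(1-r)^{-1/2}dr
$$
is positive and non-decreasing, and hence so is $W(\zeta)/\sqrt\zeta$. In particular $U$ and $W$ are continuous, strictly increasing and unbounded on $[0,\infty)$. If $\theta$ solves \eqref{cell}, it is continuous and its support is $[0,L]$, where $W(L)=1$.

\begin{lemma}\label{l.slide}
Let $Y_1\le Y_2$ be delays, and let $\theta_1,\theta_2$ solve the corresponding cell problems. Then either $\kappa_1<\kappa_2$ or $\theta_1=\theta_2$. In the second case $Y_1=Y_2$ a.s.\ on $\{Y_1<L_1\}$.
\end{lemma}

\begin{proof}
Suppose $\kappa_1\ge\kappa_2$. Let $h\ge0$ be the least number such that $\chi_1(\cdot+h)\ge\chi_2$. It exists because $L_1$ has this property.

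Assume that $h>0$. Then $U_1(\cdot+h)>U_2$ on $(-h,\infty)$, and since $\PP(Y_1<h)>0$ we get $W_1(\cdot+h)>W_2$ on $[0,\infty)$. Hence $L_1-h<L_2$ and $\theta_1(\cdot+h)\le\theta_2$, with strict inequality just to the left of $L_2$. Therefore
$$
\chi_1(\cdot+h)-\chi_2=\kappa_1-\kappa_2+I_+\big(\theta_2-\theta_1(\cdot+h)\big)>0\qquad\text{on }[0,L_2).
$$
Fix $L'>0$ with $L_1-h<L'<L_2$, and take $h'<h$ close to $h$. Then $\chi_1(\cdot+h')\ge\chi_2$ on $[0,L']$ by compactness, and $\chi_1(\cdot+h')=\kappa_1\ge\chi_2$ on $[L',\infty)$. This contradicts the minimality of $h$.

So $h=0$, which gives $W_1\ge W_2$ and $\theta_1\le\theta_2$. As $\kappa_1\ge\kappa_2$, we obtain $\theta_1=\theta_2$. Then $\EE\,U_1(L_1-Y_1)=\EE\,U_1(L_1-Y_2)=1$, and the last assertion follows because $U_1$ is strictly increasing.
\end{proof}

\begin{lemma}\label{l.cell}
The cell problem has exactly one solution. The value $\Gamma[Y]$ is continuous on the set of delays with respect to convergence in law in $[0,\infty]$. For some $c,C>0$ depending only on $f$,
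\begin{equation}\label{size}
\Gamma[Y]\asymp L,\qquad cL\,\PP(Y\le L/2)\le1\le CL\,\PP(Y\le L).
\end{equation}
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma \ref{l.slide}. Let $\mathcal C$ be the set of non-increasing functions $\vartheta$ on $[0,\infty)$ with $f(\sqrt\zeta)\le\vartheta(\zeta)\le1_{[0,1]}(\zeta)$. It is convex and compact in $L^3(0,1)$.

Let $\kappa_\vartheta$ and $U_\vartheta$ be given by \eqref{celldef}. By H\"older's inequality, $\kappa_\vartheta$ and $U_\vartheta\in C[0,1]$ depend continuously on $\vartheta$. By compactness, $\kappa_\vartheta\asymp1$ and $c\le U_\vartheta(1/2)\le U_\vartheta(1)\le C$.

For $\theta=\vartheta(\cdot/L)$ we have
$$
\kappa^2=L\kappa_\vartheta^2,\qquad W(L\zeta)=L\,\EE\,U_\vartheta(\zeta-Y/L).
$$
The function $L\mapsto L\,\EE\,U_\vartheta(1-Y/L)$ is continuous and increases strictly from $0$ to $\infty$. So there is a unique $L=L(\vartheta,Y)$ with $W(L)=1$, and it is continuous in $(\vartheta,Y)$. With this $L$, set $\mathcal S(\vartheta,Y)(\zeta)=f(W(L\zeta))$.

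Since $W(L\zeta)\le\sqrt\zeta$ for $\zeta\le1$ and $W(L\zeta)\ge1$ for $\zeta\ge1$, the map $\mathcal S$ takes values in $\mathcal C$. It is jointly continuous, because $y\mapsto U_\vartheta(\zeta-y/L)$ is continuous on $[0,\infty]$. Schauder's theorem gives a fixed point of $\mathcal S(\cdot,Y)$, and thus a solution. The fixed point is unique and $\mathcal C$ is compact, so it depends continuously on $Y$. The bounds on $\kappa_\vartheta$ and $U_\vartheta$ give \eqref{size}.
\end{proof}

We next record the regularity of the solution. Let
$$
\mathsf D B(\zeta)=\frac1{2\sqrt\pi}\int_0^\infty\big(B(\zeta)-B(\zeta+r)\big)\frac{dr}{r^{3/2}} .
$$
We use the following classical facts \cite[Chapters 1--2]{SKM}. Locally, half-integration maps $L^\infty$ into $C^{1/4}$, $C^{1/4}$ into $C^{3/4}$, and $C^{3/4}$ into $C^1$. Moreover $\mathsf DI_+h=h$ for H\"older continuous $h$ with compact support.

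Thus $\chi\in C^{1/4}$, and $U$, $W$, $\theta$ are locally $C^{3/4}$. Extending $\theta$ to a function in $C_c^{3/4}(\R)$, we see that $\chi$ is Lipschitz on $\R$ and
\begin{equation}\label{Dchi}
\mathsf D\chi=-f(W)\ \text{ on }[0,\infty),\qquad\mathsf D\chi\ge-1\ \text{ on }(-\infty,0].
\end{equation}
The inequality holds because, for $\zeta\le0$, the quantity $-\mathsf D\chi(\zeta)=\frac1{2\sqrt\pi}\int_0^\infty\chi(r)(r-\zeta)^{-3/2}dr$ is increasing in $\zeta$. Finally, by Fubini's theorem,
$$
\int_0^\infty\theta\,U'=2\int_0^\infty\chi'\,I_+\theta=2\int_0^\infty\chi'(\kappa-\chi)=\kappa^2 .
$$
If $Y$ only takes the values $0$ and $\infty$, then $W=\PP(Y=0)\,U$, and this identity gives
\begin{equation}\label{twovalues}
\Gamma[Y]=G_c/\PP(Y=0).
\end{equation}

\subsection{Barriers}

Fix $v\in(0,1)$. A \emph{profile} is a bounded Lipschitz function $B$ on $\R$ which vanishes on $(-\infty,-1]$. For $\lambda<\infty$ define
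\begin{align*}
\sP_\lambda B(\zeta)&=\frac1{2\sqrt\pi}\int_0^\infty\big(B(\zeta)-\EE\,B(\zeta+r-v\Theta^\lambda_r)\big)\frac{dr}{r^{3/2}},\\
\sR_\lambda B(\zeta)&=\frac2{\sqrt\pi}\int_0^\infty\EE\,B(\zeta-r-v\Theta^\lambda_r-vD^\lambda)\,\frac{dr}{\sqrt r},
\end{align*}
and $\mathcal N_\lambda B=\sP_\lambda B+f(\sR_\lambda B)$. Let $l$ be an affine function with slope $v$, and set $\beta(t,x)=B(\zeta)$ with $\zeta=(l(t)-x)/\eps$. A change of variables gives
\begin{equation}\label{scaling}
R\beta=\eps^{1/2}\,\sR_{\lambda_\eps}B(\zeta),\qquad P\beta+f_\eps(R\beta)=\eps^{-1/2}\mathcal N_{\lambda_\eps}B(\zeta).
\end{equation}
We introduce the critical load
\begin{equation}\label{kc}
k_c(v)=\Gamma_\lambda(v)^{1/2}\Big(\frac{1+v}{1-v}\Big)^{1/4}\ \text{ if }\lambda<\infty,\qquad k_c(v)=\infty\ \text{ if }\lambda=\infty .
\end{equation}

\begin{lemma}\label{l.wave}
Let $\lambda<\infty$, let $W$ be the opening of the cell problem for $Y_v$, and let $W_v=W(\cdot/\alpha)$. There is a non-decreasing profile $\Phi$, vanishing on $(-\infty,0]$, such that $\Phi(\infty)=k_c(v)$, $\sR_\lambda\Phi=W_v$, and $\sP_\lambda\Phi\ge-f(W_v)$ with equality on $[0,\infty)$.
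\end{lemma}

\begin{proof}
Write $n(p)=v\,\mu_\lambda(vp)^{-1/2}$. This is the Laplace transform of a positive measure of mass $v<1$ on $[0,\infty)$. By the binomial series, $(1-n)^{-1/2}$ is the transform of a positive measure $q$ of mass $(1-v)^{-1/2}$. Set
$$\chi_v=\sqrt\alpha\,\chi(\cdot/\alpha),\qquad\Phi=q*\chi_v .$$
Then $\Phi(\infty)=\kappa\sqrt{\alpha/(1-v)}=k_c(v)$.

Note that $\gamma_\lambda(vp)=p\,n(p)$. The operator $\sR_\lambda$ is a convolution on the half-line, with Laplace symbol $2/\big(\mu_\lambda(vp)\sqrt{p(1+n)}\big)$. By \eqref{delayLT}, the product of this symbol with $(1-n)^{-1/2}$ equals $2\alpha^{-1}p^{-1/2}\,\EE e^{-p\alpha Y_v}$. Since $2\alpha^{-1}I_-\chi_v=U(\cdot/\alpha)$, we get $\sR_\lambda\Phi=W_v$.

For imaginary $p$, the operator $\sP_\lambda$ multiplies $e^{p\zeta}$ by
$$(\gamma_\lambda(vp)-p)^{1/2}=(-p)^{1/2}(1-n(p))^{1/2}.$$
The principal roots factor because $\operatorname{Re}(1-n)>0$. The symbol of $\mathsf D$ is $(-p)^{1/2}$, so $\sP_\lambda(q*B)=\mathsf DB$ for $B\in C_c^\infty$. By dominated convergence this extends to bounded Lipschitz $B$. Hence $\sP_\lambda\Phi=(\mathsf D\chi)(\cdot/\alpha)$, and we conclude by \eqref{Dchi}.
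\end{proof}

\begin{lemma}\label{l.barrier}
Let $\lambda_\eps\to\lambda\in[0,\infty]$.
\begin{itemize}
\item[(i)] Let $0\le k_1<k_c(v)$. There are $Z,c>0$ and a profile $B\ge0$ such that $B>k_1$ on $[Z,\infty)$ and, for small $\eps$, $\mathcal N_{\lambda_\eps}B\ge c$ on $(-\infty,Z]$.
\item[(ii)] Let $\lambda<\infty$ and $k_1>k_c(v)$, and define $Z_0$ by $W_v(Z_0)=3$. For every $Z>Z_0$ there are $c>0$ and a profile $B\le k_1$ such that $B\le0$ on $(-\infty,0]$ and, for small $\eps$, $\sR_{\lambda_\eps}B(Z_0)\ge2$ and $\mathcal N_{\lambda_\eps}B\le-c$ on $[0,Z]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let first $\lambda<\infty$. The variables $\Theta_r^{\lambda_\eps}$ and $D^{\lambda_\eps}$ converge in law, and $\EE|r-v\Theta_r^{\lambda_\eps}|\le2r$. So for every profile $B$, we have $\sP_{\lambda_\eps}B\to\sP_\lambda B$ and $\sR_{\lambda_\eps}B\to\sR_\lambda B$ uniformly on $(-\infty,Z]$. It therefore suffices to prove the inequalities for $\lambda$, with a margin.

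Given $Z$, let $0\le\Psi\le1$ be a Lipschitz function equal to $1$ on $[0,Z]$ and supported in $[-1,Z+1]$. The functions $\sP_\lambda\Psi$ and $\sR_\lambda\Psi$ are continuous and bounded on $(-\infty,Z]$. Moreover
\begin{equation}\label{cutoff}
\min_{[0,Z]}\sP_\lambda\Psi>0 .
\end{equation}
Indeed, for $\zeta\in[0,Z]$ the difference $\Psi(\zeta)-\EE\,\Psi(\zeta+r-v\Theta_r^\lambda)$ is non-negative, and it tends to $1$ as $r\to\infty$ by \eqref{moments}.

For (i), choose $\nu\in(0,1)$ and $Z$ with $\nu\Phi(Z)>k_1$. Set $B=\nu\Phi+\delta\Psi$ with $\delta>0$ small, and let $\zeta\le Z$. Where $W_v\le1$,
$$
\mathcal N_\lambda B\ge f(\nu W_v)-\nu f(W_v)-C\delta\ge(1-\nu)f(\nu)-C\delta>0 .
$$
Where $W_v\ge1$ we have $\sP_\lambda\Phi=0$, so $\mathcal N_\lambda B\ge\delta\sP_\lambda\Psi$ and \eqref{cutoff} applies.

For (ii), choose $\nu>1$ with $\nu k_c(v)<k_1$. Set $B=\nu\Phi-\delta\Psi$ with $\delta>0$ small, so that $\sR_\lambda B(Z_0)\ge3$, and let $0\le\zeta\le Z$. Where $W_v\le\nu^{-1/2}$,
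$$
\mathcal N_\lambda B\le f(\nu W_v)-\nu f(W_v)+C\delta\le-(\nu-1)f(\nu^{-1/2})+C\delta<0 .
$$
Elsewhere $\sR_\lambda B\ge\nu^{1/2}-C\delta\ge1$, so $\mathcal N_\lambda B=\sP_\lambda B\le-\delta\sP_\lambda\Psi$.

It remains to prove (i) for $\lambda=\infty$. Take $B(\zeta)=(k_1+1)\min\{1,\zeta^+/Z\}$. Then $|\sP_{\lambda_\eps}B|\le C(k_1+1)Z^{-1/2}$ with an absolute constant $C$. Fix $Z$ so that this is at most $\frac12f(\frac12)$. On $(-\infty,Z]$ we have $\sR_{\lambda_\eps}B\le C(k_1+1)\sqrt Z\,\PP(vD^{\lambda_\eps}\le Z)$, and
$$\PP(vD^{\lambda_\eps}\le Z)\le e/\mu_{\lambda_\eps}(v/Z)\to0 .$$
Hence $\mathcal N_{\lambda_\eps}B\ge\frac12f(\frac12)$ there, for small $\eps$.
\end{proof}

\section{Proofs of the main results}\label{s.proofs}

\subsection{Proof of Theorem \ref{t.exist}}

{\bf Existence.} Take $\phi,w,\tau$ from Proposition \ref{p.obstacle}. Then $g-\tau\in L^2((0,T)\times K)$ for all $T$. Lemma \ref{l.linear} gives a solution $u$ of \eqref{weak} with $\jump u=RJ(g-\tau)=w$. As $w$ is non-decreasing in time, $\xi=w$. If $x>0$ and $w(t,x)>0$, then $x<a_\eps(t)$, so $\phi(t,x)>0$ by Lemma \ref{l.interval}. Thus \eqref{obstacle} implies \eqref{law}.

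\medskip\noindent
{\bf Uniqueness.} Call this solution $(u_1,\tau_1)$, and let $(u_2,\tau_2)$ be a weak solution with $w_2\ge0$. For $x>0$ set $q_i=f_\eps(w_i)-\tau_i$. By \eqref{law} we have $q_i\ge0$, and $q_1\dot w_1=0$ a.e. With $z=w_2-w_1$,
$$
(\tau_2-\tau_1)\dot z=\big(f_\eps(w_2)-f_\eps(w_1)\big)\dot z+q_2\dot w_1+q_1\dot w_2-q_2\dot w_2 .
$$
We claim that, for a.e.\ $x>0$, each of the last three terms has non-negative integral over $(0,t)$. This is clear for $q_2\dot w_1$.

The function $q_1(\cdot,x)$ is non-negative. It is non-increasing by \eqref{ahead} as long as $x>a_\eps(t)$, and it is zero afterwards. It is therefore a positive superposition of indicators of intervals $(0,t')$. Since $\int_0^{t'}\dot w_2=w_2(t')\ge0$, the claim holds for $q_1\dot w_2$.

Finally, $q_2\dot w_2=0$ a.e.\ outside the open set of times where $w_2<\xi_2$. On each component $(t',t'')$ of this set in $(0,t)$, the function $\xi_2$ is constant and equal to $w_2(t')$. Thus
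$$
-\int_{t'}^{t''}q_2\dot w_2=\int_{w_2(t'')}^{\xi_2}\Big(f_\eps(r)-f_\eps(\xi_2)\frac r{\xi_2}\Big)dr\ge0 ,
$$
and the claim is proved.

We now apply \eqref{energy} to $\tilde u=u_2-u_1$. By the claim and \eqref{trace}, for $t\le T$,
\begin{align*}
\tfrac12\|\dot{\tilde u}(t)\|_{L^2}^2+\eta\int_0^t\|\nabla\dot{\tilde u}\|_{L^2}^2&\le C\int_0^t\!\!\int_K|z||\dot z|\le CT\int_0^t\|\dot z\|^2_{L^2(K)}\\
&\le\eta\int_0^t\|\nabla\dot{\tilde u}\|_{L^2}^2+C'\int_0^t\|\dot{\tilde u}\|_{L^2}^2 .
\end{align*}
Gronwall's lemma gives $u_1=u_2$, and then $\tau_1=\tau_2$. \qed

\subsection{Proof of Theorem \ref{t.cell}}

Existence, uniqueness and continuity follow from Lemma \ref{l.cell} and \eqref{delayLT}. If $v=0$, or if $\lambda=0$ and $m=0$, then $Y_v=0$ and \eqref{twovalues} gives the value $G_c$.

Let now $\lambda>0$ or $m\ne0$, and let $0<v<v'<1$. By \eqref{delay}, $Y_v\le Y_{v'}$, with strict inequality on $\{Y_v>0\}$. Moreover $\PP(0<Y_v<\delta)>0$ for every $\delta>0$. Indeed, if $\lambda>0$ then $Y_v>0$ a.s., while if $\lambda=0$ then $N^0$ is a compound Poisson process with jump density $-m'>0$. Lemma \ref{l.slide} gives $G_c\le\Gamma_\lambda(v)<\Gamma_\lambda(v')$. Hence $\Gamma_\lambda$ is strictly increasing on $[0,1)$.

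In case (a) we have $Y_v=b(E_1+E_2/\alpha^2)$, where $b=\lambda v/\alpha$ may be assumed positive. Hence, for all $L>0$,
$$
\PP(Y_v\le L)\asymp\min\{1,\sqrt{L/b}\}\,\min\{1,\alpha\sqrt{L/b}\} .
$$
By \eqref{size}, the length of the process zone satisfies $\min\{L,\ \alpha L^{3/2}b^{-1/2},\ \alpha L^2/b\}\asymp1$. That is, $L\asymp1+(b/\alpha^2)^{1/3}+(b/\alpha)^{1/2}$, which is the assertion.

In case (b), let $\bar Y=0$ on $\{Y_v=0\}$ and $\bar Y=\infty$ elsewhere. For $v>0$, letting $p\to\infty$ in \eqref{delayLT} gives $\PP(\bar Y=0)=\alpha/\sqrt{\bar\mu(\bar\mu-v^2)}$. Since $Y_v\le\bar Y$, the bound follows from Lemma \ref{l.slide} and \eqref{twovalues}. Replacing $m$ by $m(\cdot/t_*)$ replaces $Y_v$ by $t_*Y_v$, which tends to $\bar Y$. We conclude by Lemma \ref{l.cell}. \qed

\subsection{Trapping the process zone}

From now on $\lambda_\eps\to\lambda$, and we write $\phi_\eps$ for $\phi$. If $\lambda<\infty$, then
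\begin{equation}\label{kconv}
k_\eps\to k\quad\text{locally uniformly.}
\end{equation}
Indeed, $\Theta_r\to r$ in probability, uniformly for bounded $r$. As $g$ is monotone in time, for every $\delta>0$ we get $k(t-\delta,x)-o(1)\le k_\eps(t,x)\le k(t+\delta,x)+o(1)$ locally uniformly, and $k$ is continuous.

In the next two proofs $l$ is affine with slope $v\in(0,1)$, and
$$
\zeta=\frac{l(t)-x}\eps,\qquad\beta=B(\zeta),\qquad\Sigma=\{t_0-\rho\le t\le t_1,\ x\ge l(t)-2\rho\}.
$$
We always take $\eps Z<\rho$. Then, for a point of $\Sigma$ with $t\ge t_0$ and $\zeta\le Z$, the square $Q$ of Lemma \ref{l.contact} lies in $\Sigma$. Constants $C_\eps$ may depend on $\eps$, but not on the small parameter $d$ used below.

\begin{proposition}\label{p.upper}
Let $0\le t_0<t_1$. Assume that $k(t,l(t))<k_c(v)$ on $[t_0,t_1]$ and that $\limsup_\eps a_\eps(t_0)<l(t_0)$. Then $\limsup_\eps a_\eps(t)\le l(t)$ on $[t_0,t_1]$.
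\end{proposition}

\begin{proof}
Choose $\rho>0$ and $k_1<k_c(v)$ such that, for small $\eps$, we have $a_\eps(t_0)<l(t_0)-2\rho$ and $k_\eps\le k_1$ on $\Sigma\cap\{\zeta\ge0\}$. For $\lambda<\infty$ this is possible by \eqref{kconv}, and for $\lambda=\infty$ we take $k_1=\bar k$. Let $B,Z,c$ be given by Lemma \ref{l.barrier}(i).

On $\Sigma\cap\{\zeta\ge Z\}$ we have $\phi_\eps\le k_\eps<\beta$. On $\Sigma\cap\{\zeta\le Z\}$ we have $x>a_\eps(t_0)\ge0$, so there $\phi_\eps=0\le\beta$ as long as $t\le t_0$.

Suppose that $\phi_\eps>\beta$ somewhere in $\Sigma$. Recall that $\phi_\eps\to0$ as $x\to\infty$. So for every small $d>0$ there is a first time at which $\phi_\eps-\beta=d$ at some point $z=(t,x)\in\Sigma$. At this point $t>t_0$, $\zeta<Z$, $x>a_\eps(t_0)$ and $\phi_\eps(z)>0$.

On the quadrant $\{t'\le t,\ x'\ge x\}$ we have $\phi_\eps=0$ for $t'\le t_0$, and $\phi_\eps\le\beta+d$ for $t'\ge t_0$. Hence $w_\eps(z)\le R\beta(z)+C_\eps d$. Lemma \ref{l.contact}(i) and \eqref{scaling} give
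$$
c\,\eps^{-1/2}-C_\eps d\le P\beta(z)+f_\eps(w_\eps(z))\le C_* .
$$
Letting $d\to0$, we reach a contradiction if $\eps$ is small. Thus $\phi_\eps\le\beta$ on $\Sigma$, and $a_\eps\le l+\eps$ on $[t_0,t_1]$.
\end{proof}

\begin{proposition}\label{p.lower}
Let $\lambda<\infty$ and $0\le t_0<t_1$. Let $p$ be Lipschitz, with $0\le\dot p\le\bar v<1$ and $p=0$ on $(-\infty,0]$. Assume that on $[t_0,t_1]$ it has constant slope $v>0$ and $k(t,p(t))>k_c(v)$. If $\liminf_\eps\ell^-_\eps\ge p$ on $[0,t_0]$, then the same holds on $[0,t_1]$.
\end{proposition}

\begin{proof}
Let $l(t)=p(t_0)-h+v(t-t_0)$, with $h>0$ so small that $k(t,l(t))>k_c(v)$ on $[t_0,t_1]$. By \eqref{kconv} there are $\rho\le h/4$ and $k_2>k_1>k_c(v)$ such that $k_\eps\ge k_2$ on $\Sigma\cap\{\zeta\ge0\}$ for small $\eps$. Fix $Z$ so large that, for $y=Z-Z_0$ and small $\eps$, the bound of Lemma \ref{l.wake} is less than $k_2-k_1$. Let $B,c$ be given by Lemma \ref{l.barrier}(ii). Note that $\beta\le0\le\phi_\eps$ where $\zeta\le0$.

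{\bf Step I.} We show that $\beta\le\phi_\eps$ on $\Sigma\cap\{t\le t_0\}$. Since $\ell_\eps^-$ is monotone and $p$ is continuous, $\ell^-_\eps\ge p-h/2$ on $(-\infty,t_0]$ for small $\eps$. If $t_0-\rho\le t\le t_0$ and $x\le l(t)$, then for all $t'\le t$
$$
\ell^-_\eps(t')\ge p(t_0)-\rho-h/2-\bar v(t-t')\ge x+h/4-\bar v(t-t').
$$
Lemma \ref{l.wake} with $y=h/(4\eps)$ gives $\phi_\eps>k_1\ge\beta$ at these points of $\Sigma$, for small $\eps$.

{\bf Step II.} Suppose that $\beta\le\phi_\eps+d$ on $\Sigma\cap\{t\le t^*\}$, where $t^*\in[t_0,t_1]$ and $d\ge0$ is small, depending on $\eps$. Let $t\in[t_0,t^*]$ and $\zeta\le Z$. A point of the quadrant $\{t'\le t,\ x'\ge x\}$ lies in $\Sigma$ if $t'\ge t_0-\rho$. Otherwise $l(t')-x'\le\eps Z-v\rho<0$ for small $\eps$, so $\beta\le0$ there. Therefore
\begin{equation}\label{wlower}
w_\eps\ge R\beta-C_\eps d\qquad\text{for }t_0\le t\le t^*,\ \zeta\le Z .
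\end{equation}
By \eqref{scaling}, $w_\eps(t,l(t)-\eps Z_0)\ge\sqrt\eps$ for $t\in[t_0,t^*]$. Since $w_\eps$ is non-decreasing in time and $\ell^-_\eps(t_0)\ge l(t_0)$, we deduce
\begin{equation}\label{tiplower}
\ell^-_\eps\ge p-h-\eps Z_0\qquad\text{on }(-\infty,t^*].
\end{equation}
Lemma \ref{l.wake} with $y=Z-Z_0$ now gives $\phi_\eps>k_1\ge\beta$ on $\Sigma\cap\{t_0\le t\le t^*,\ \zeta\ge Z\}$.

{\bf Step III.} Suppose that $\beta>\phi_\eps$ somewhere in $\Sigma$. For small $d>0$, let $t^*$ be the first time at which $\beta-\phi_\eps=d$ at some point $z\in\Sigma$. By the previous steps, $t^*>t_0$ and $0<\zeta<Z$ at $z$. Lemma \ref{l.contact}(ii), \eqref{wlower} and \eqref{scaling} give
$$
-C_*\le P\beta(z)+f_\eps(w_\eps(z))\le-c\,\eps^{-1/2}+C_\eps d .
$$
Letting $d\to0$, we reach a contradiction if $\eps$ is small. So Step II applies with $d=0$ and $t^*=t_1$. As $h$ is arbitrarily small, \eqref{tiplower} concludes the proof.
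\end{proof}

\subsection{Proof of Theorem \ref{t.limit}}

The functions $\ell_\eps^\pm$ and $a_\eps$ are monotone, so their pointwise convergence to a continuous limit is locally uniform.

\medskip\noindent
{\bf Proof of (i).} Apply Proposition \ref{p.upper} with $t_0=0$ and $l(t)=h+vt$, where $h,v>0$ are arbitrarily small.

\medskip\noindent
{\bf Proof of (ii).} By Theorem \ref{t.cell}, $k_c$ is an increasing homeomorphism of $[0,1)$ onto $[\sqrt{G_c},\infty)$. Let $V$ be its inverse, extended by $0$ to $[0,\sqrt{G_c}]$. Since
$$2\log k_c(v)=\log\Gamma_\lambda(v)+\operatorname{artanh}v$$
and $\Gamma_\lambda$ is non-decreasing, $V$ is Lipschitz with constant $2/\sqrt{G_c}$. The criterion \eqref{griffith} is equivalent to
$$
\dot\ell=V(k(t,\ell)).
$$
This equation has a unique solution with $\ell(0)=0$. It is $C^1$, and $\dot\ell\le V(\bar k)<1$.

Fix $T>0$ and $0<\delta<1-V(\bar k)$. On a partition $\{t_j\}$ of $[0,T]$, let $p^\pm$ be the polygons which start from $0$ and have on $[t_j,t_{j+1}]$ the slopes
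$$
v^+_j=V\big(k(t_j,p^+(t_j))\big)+\delta,\qquad v^-_j=\max\big\{0,\ V\big(k(t_j,p^-(t_j))\big)-\delta\big\}.
$$
For a fine enough partition, $V(k(t,p^\pm(t)))$ oscillates by less than $\delta$ on each interval. On $[t_j,t_{j+1}]$ we then have $k(t,p^+)<k_c(v_j^+)$, and also $k(t,p^-)>k_c(v_j^-)$ if $v_j^->0$.

We argue by induction on $j$. Proposition \ref{p.upper}, with $l=p^++h$ on $[t_j,t_{j+1}]$ and $h>0$ small, gives $\limsup a_\eps\le p^+$. Proposition \ref{p.lower} gives $\liminf\ell^-_\eps\ge p^-$; on the intervals where $v_j^-=0$ this follows from monotonicity alone. Finally $|\dot p^\pm-V(k(t,p^\pm))|\le2\delta$, so $|p^\pm-\ell|\le C_T\delta$ by Gronwall's lemma. Hence $\ell_\eps^-$, $\ell_\eps^+$ and $a_\eps$ all converge to $\ell$.

\medskip\noindent
{\bf Proof of (iii).} By (ii), Lemma \ref{l.wake} and \eqref{kconv}, $\phi_\eps\to\phi_0:=k\,1_{\{x<\ell(t)\}}$ locally uniformly off the curve $x=\ell(t)$. For $t\le T$ these functions are uniformly bounded and vanish outside a fixed compact set. Each line of slope $\pm1$ meets the curve only once. Moreover $\Theta_r\to r$ and $D\to0$ in probability. By dominated convergence, locally uniformly,
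$$
w_\eps=R\phi_\eps\ \to\ w_0(t,x):=\frac2{\sqrt\pi}\int_0^\infty\phi_0(t-r,x+r)\frac{dr}{\sqrt r},
$$
which is Kostrov's formula \cite{Kostrov}. In the same way, using \eqref{ahead}, $\tau_\eps\to\tau_0$ in $L^1_{\rm loc}$ off the curve. Here $\tau_0=0$ for $x<\ell(t)$, and
$$
\tau_0(t,x)=g(t,x)+\frac1{2\sqrt\pi}\int_{r_*}^\infty k(t-r,x-r)\frac{dr}{r^{3/2}}\qquad\text{for }x>\ell(t),
$$
where $x-r_*=\ell(t-r_*)$. As $x\downarrow\ell(t)$ we have $r_*\sim(x-\ell)/(1-\dot\ell)$ and $\sqrt{\pi r_*}\,\tau_0\to k(t,\ell)$. This gives the value of $K_{\rm III}$.

Since $\tau_\eps\ge0$ and $\dot w_\eps\ge0$, inequality \eqref{energy} yields for $t\le T$
$$
\tfrac12\|\dot u_\eps(t)\|_{L^2}^2+\tfrac12\|\nabla u_\eps(t)\|_{L^2}^2\le\|g\|_\infty\int_{-x_g}^{x_g}w_\eps(T,x)\,dx\le C_T .
$$
Let $u_0$ be a weak* limit point. The viscous stress is the time derivative of $\eta_\eps\nabla u_\eps+m(\cdot/\eps)*\nabla u_\eps$, which tends to zero in $L^\infty(0,T;L^2)$. We may therefore pass to the limit in \eqref{weak}, tested with compactly supported functions of $(t,x,y)$ which are smooth up to each side of $K$ and vanish near the path of the tip.

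It follows that $u_0$ starts from rest and solves the wave equation in $\Omega$. Its normal stress on both sides of $K$ is $\tau_0-g$ away from the tip, and its opening is $w_0$, which vanishes for $x\ge\ell(t)$. Since $u_0$ is odd in $y$, its traces are $\pm w_0/2$. Uniqueness for the Dirichlet problem in each half-plane determines $u_0$, so the whole family converges. \qed

\appendix
\section{Appendix}

We recall the linear theory used above.

\begin{lemma}\label{l.linear}
Let $\eta>0$, and let $h\in L^2((0,T)\times K)$ for all $T$. There is a unique $u$, belonging to $H^1(0,T;\U)\cap H^2(0,T;\U^*)$ for all $T$, which has zero initial data and solves \eqref{weak} with $h$ in place of $g-\tau$. It is odd in $y$, its opening is $RJh$, and
\begin{equation}\label{energy}
\tfrac12\|\dot u(t)\|_{L^2}^2+\tfrac12\|\nabla u(t)\|_{L^2}^2+\eta\int_0^t\|\nabla\dot u\|_{L^2}^2\le\int_0^t\!\!\int_Kh\,\jump{\dot u}.
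\end{equation}
\end{lemma}

\begin{proof}
Testing with $\dot u$ gives \eqref{energy}. The memory term contributes a non-negative amount, because $m$ is a positive superposition of decaying exponentials. Together with \eqref{trace}, this gives uniqueness, and existence by the Galerkin method.

By causality we may assume that $h=0$ for large $t$. Then $u$ grows at most linearly in $\U$. For $s>0$, its Laplace--Fourier transform solves $\partial_y^2\hat u=(\gamma(s)^2+\omega^2)\hat u$ for $y\ne0$, with $-\mu(s)\partial_y\hat u=\hat h$ at $y=0^\pm$. Hence
$$
\hat u=\operatorname{sign}(y)\,\frac{\hat h\;e^{-|y|\sqrt{\gamma^2+\omega^2}}}{\mu\sqrt{\gamma^2+\omega^2}} .
$$
By \eqref{symbols}, the jump of this function is the transform of $RJh$.
\end{proof}

\end{document}
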